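\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\oW}{\overline{\mathcal{W}}}
\newcommand{\oZ}{\mathring{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
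\newcommand{\bc}{\mathbf{c}}
\newcommand{\La}{{\textstyle\bigwedge}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\HP}{\operatorname{HP}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\Large\bf Shifted Yangians and the classification of\\[2pt]
quantizations of slices in the affine Grassmannian}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
Kamnitzer, Webster, Weekes and Yacobi quantized the transverse slices $\W_\mu$ and $\oW^\la_\mu$ in the affine Grassmannian by shifted Yangians and their truncations. We prove a converse, in every finite type and for every coweight $\mu$, dominant or not. For a simple group, the infinite dimensional Poisson scheme $\W_\mu$ is rigid, and the shifted Yangian is its only quantization. For a semisimple group, the other quantizations are Moyal twists by shifts of the spectral parameters. We also classify all quantizations of $\oW^\la_\mu$. For dominant $\mu$ they are the truncated shifted Yangians, as those authors conjectured; for general $\mu$ we determine exactly when there are others.
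\end{quote}}

\section{Introduction}

The main theorem of Kamnitzer-Webster-Weekes-Yacobi \cite[Theorem A]{KWWY} constructs quantizations of three Poisson schemes attached to a complex semisimple group $G$: the congruence subgroup $G_1[[t^{-1}]]$, its orbits $\W_\mu$ in the thick affine Grassmannian, and the slices $\oW^\la_\mu\subset\W_\mu$ to Schubert varieties. In this paper we find all quantizations of these schemes. In particular, for simple $G$ we show that the shifted Yangian is determined by its classical limit as a Poisson algebra. No coproduct, grading or symmetry has to be assumed.

\subsection{Slices and their known quantizations}
A {\bf quantization} of a Poisson algebra $A_0$ is a flat, $\hbar$-adically complete $\C[[\hbar]]$-algebra $A$ together with a Poisson isomorphism $A/\hbar A\cong A_0$. Isomorphisms of quantizations are required to induce the identity on $A_0$.

In \cite{KWWY} the coweight $\mu$ is dominant, $\W_\mu$ is quantized by the shifted Yangian $Y_\mu$, and a family of quotients $Y^\la_\mu(\bc)$ is shown to quantize $\oW^\la_\mu$ up to nilpotents. The theory of Coulomb branches has since removed the nilpotents and extended the construction to arbitrary $\mu$ \cite{BFN,FKPRW,We,NW}. We work in this generality. Write
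\[
\la_i=\langle\la,\al_i\rangle,\qquad \la-\mu=\sum_{i\in I}m_i\al_i^\vee,\qquad J=\{i\in I: m_i>0\}.
\]
The parameter $\bc$ lies in the vector space $S$ with coordinates $c_i^{(r)}$, for $i\in I$ and $1\le r\le\la_i$. We identify it with the tuple of polynomials $C_i(u)=u^{\la_i}+\sum_r c_i^{(r)}u^{\la_i-r}$. Let $S_0\subset S$ be the subspace on which $c_i^{(r)}=0$ for $i\notin J$, and $\sum_{i\in K}c_i^{(1)}=0$ for every connected component $K$ of the subdiagram $J$. (Terms with $\la_i=0$ are omitted.) We call a component $K$ of $J$ {\bf unframed} if $\la_i=0$ for all $i\in K$. Since the Cartan matrix is of finite type, there are no unframed components when $\mu$ is dominant.

\subsection{The classification}
Each simple factor of $G$ gives a derivation of $Y_\mu$, which translates the spectral parameter of that factor. Let $\fz$ be the span of these derivations. Similarly, each unframed component gives a derivation of $Y^\la_\mu(\bc)$, and we let $\fz_0$ be the span of those. If $\Theta$ is an antisymmetric $2$-tensor in commuting derivations of an algebra $A$, we write $A^\Theta$ for the {\bf Moyal twist} of $A$, whose product is the old product composed with $\exp(\hbar\Theta/2)$.

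\begin{itheorem}\label{th:main}
Let $G$ be semisimple, let $\mu$ be any coweight and let $\la\ge\mu$ be dominant.
\begin{enumerate}
\item Every quantization of $\W_\mu$ is isomorphic to $Y_\mu^\Theta$ for a unique $\Theta\in\hbar(\La^2\fz)[[\hbar]]$. Thus if $G$ is simple, then $Y_\mu$ is the only quantization of $\W_\mu$, and the Yangian is the only quantization of $G_1[[t^{-1}]]$.
\item Every closed ideal of $Y_\mu$ whose quotient quantizes the subscheme $\oW^\la_\mu\subset\W_\mu$ is the kernel of $Y_\mu\to Y^\la_\mu(\bc)$ for a unique $\bc\in\hbar S[[\hbar]]$.
\item Every quantization of $\oW^\la_\mu$ is isomorphic to $Y^\la_\mu(\bc)^\Theta$ for unique $\bc\in\hbar S_0[[\hbar]]$ and $\Theta\in\hbar(\La^2\fz_0)[[\hbar]]$. Thus all its quantizations are truncated shifted Yangians if and only if $J$ has at most one unframed component.
\end{enumerate}
\end{itheorem}

There is also a graded version (Corollary \ref{co:universal}). For simple $G$ and dominant $\mu$, it says that every filtered algebra whose associated graded Poisson algebra is $\cO(\W_\mu)$ is the shifted Yangian. It also proves the conjecture of \cite[\S1.2, \S4.4]{KWWY} that the family $Y^\la_\mu(\bc)$ surjects onto the universal family of quantizations.

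Item (1) takes most of the work. It follows from the computation of Poisson cohomology
\[
\HP^k(\W_\mu)=\La^k\fz\qquad(k\le2).
\]
We first find all Poisson deformations of the finite dimensional slices, which gives (3). We then show that, after a twist, every deformation of $\W_\mu$ carries all sufficiently large slices along with it. The obstruction to this is a cohomology class of a current algebra, and we prove that it vanishes by using a Poisson trace on a Kleinian surface. Finally we let $\la$ tend to infinity.

\subsection{Relation to other work}
Drinfeld's uniqueness theorem, for which see Gautam-Wendlandt-Xu \cite{GWX}, characterizes the Yangian among graded \emph{Hopf} algebras quantizing $\fg[t]$. It relies on the coproduct, and so it does not apply to $Y_\mu$ for $\mu\ne0$.

For dominant $\mu$, the variety $\oW^\la_\mu$ is a conical symplectic singularity. Namikawa \cite{Na} and Losev \cite{Lo} classify the graded deformations and filtered quantizations of such varieties in terms of a terminalization, the latter building on Bezrukavnikov-Kaledin \cite{BK}; see also \cite{ACET}. When the slice has a symplectic resolution, Danilenko \cite[Appendix B.3]{Da} shows that the Beilinson-Drinfeld family surjects onto the universal Poisson deformation of the resolution. In type A, Webster-Weekes-Yacobi \cite{WWY} identify $Y^\la_\mu(\bc)$ with a parabolic W-algebra. These results do not cover $\W_\mu$, which is not of finite type and not symplectic, or the general non-dominant slice, which is not conical.

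Our treatment of the slices uses Teleman's idea \cite{Te} of recovering a Coulomb branch from two open charts, and Namikawa's idea of separating the cohomology of the smooth locus from the contribution of the codimension two leaves. The passage to $\W_\mu$ uses the product decompositions of Kamnitzer-Pham-Weekes \cite{KPW}. We do not use the reducedness conjecture of \cite{KWWY}, which holds in type A \cite{KMWY} but has been disproved in general by Besson-Hong-Yu \cite{BHY}.

\section{Slices and shifted Yangians}

\subsection{Notation}
We may assume that $G$ is adjoint. Fix a maximal torus $T$, with Lie algebra $\fh$, and opposite unipotent subgroups $N,N_-$. Put $a_{ij}=\langle\al_i^\vee,\al_j\rangle$, choose positive integers $d_i$ making $d_ia_{ij}$ symmetric, and let $h_i=d_i\al_i^\vee\in\fh$. For a Laurent series in $u^{-1}$, we write $\Res$ for the coefficient of $u^{-1}$ and $(\cdot)_+$ for the polynomial part. Cohomology has complex coefficients. An open subset of a variety is {\bf big} if its complement has codimension at least two. Passing to a big open subset of a smooth variety does not change $H^1$ or $H^2$.

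In a Poisson algebra $A$ we put $\ad f=\{f,-\}$. For a Poisson module $M$, let $\HP^*(A;M)$ be the cohomology of the complex of alternating multiderivations of $A$ with values in $M$; we omit $M$ when $M=A$. The $1$-cocycles are the Poisson derivations, and the differential of a derivation $\xi$ is
\[
d\xi(f,g)=\{\xi f,g\}+\{f,\xi g\}-\xi\{f,g\}.
\]
Let $\PD(A)$ be the vector space of isomorphism classes of flat Poisson deformations of $A$ over $\C[\ep]$, where $\ep^2=0$. If $A$ is smooth or is a polynomial ring, then $\PD(A)=\HP^2(A)$. On a smooth affine symplectic variety, the correspondence $df\leftrightarrow\ad f$ identifies de Rham and Poisson cohomology.

\subsection{Shifted Yangians}\label{se:yangians}
We follow the conventions of \cite{KPW}; see also \cite{FKPRW} and \cite[\S4]{LWW}. For any coweight $\mu$, let
\[
\W_\mu=N_1[[t^{-1}]]\,T_1[[t^{-1}]]\,t^\mu\,N_{-,1}[[t^{-1}]],\qquad \oW^\la_\mu=\W_\mu\cap\overline{G[t]t^\la G[t]}.
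\]
For dominant $\mu$ these are the spaces of \cite{KWWY}, up to a twist by $w_0$. The shifted Yangian $Y_\mu$ is a free graded $\C[\hbar]$-algebra with $Y_\mu/\hbar Y_\mu=P_\mu:=\cO(\W_\mu)$. We keep the same notation for $\hbar$-adic completions.

The three Gauss factors give $P_\mu=P^>\otimes\operatorname{Sym}(\fh[t])\otimes P^<$. Here $P^>$ and $P^<$ are polynomial rings in the PBW variables $E_\beta^{(r)}$ and $F_\beta^{(r)}$, of $T$-weights $\beta$ and $-\beta$, for $\beta$ a positive root and $r\ge1$. We write $a(p)$ for the function corresponding to $p\in\fh[t]$, normalized by
\[
H_i(u)=u^{\langle\mu,\al_i\rangle}\exp\sum_{k\ge0}a(h_it^k)u^{-k-1}.
\]
Define $E_i(f)$ and $F_i(f)$, linearly in $f\in\C[t]$, by $E_i(t^k)=E_i^{(k+1)}$ and $F_i(t^k)=F_i^{(k+1)}$. These elements and the $a(p)$ generate $P_\mu$ as a Poisson algebra. Among their relations are
\begin{equation}\label{eq:relations}
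\begin{gathered}
\{a(p),a(q)\}=0,\qquad \{E_i(f),F_j(g)\}=\delta_{ij}\Res f(u)g(u)H_i(u),\\
\{a(p),E_i(f)\}=E_i(\al_i(p)f),\qquad \{a(p),F_i(f)\}=-F_i(\al_i(p)f).
\end{gathered}
\end{equation}
The Poisson subalgebra $P^>$ is generated by the $E_i(f)$. Together with its action of $\fh[t]$, it is independent of $\mu$, and its cotangent Lie algebra at the origin is $\mathfrak n[t]$. Transposition gives an anti-Poisson involution of $P_\mu$ which exchanges $E_i(f)$ with $F_i(f)$ and preserves every slice.

For a connected component $K$ of $I$, the derivation $\tau_K$ of $Y_\mu$ is given by
\[
E_i(f)\mapsto E_i(f'),\qquad F_i(f)\mapsto F_i(f'),\qquad H_i(u)\mapsto-H_i'(u)
\]
for $i\in K$, and by zero for $i\notin K$. These derivations commute, are locally nilpotent of degree $-1$, and form a basis of $\fz$.

If $\nu$ is dominant, then $P_\nu$ is positively graded with finite dimensional pieces, and its bracket has degree $-1$ and vanishes at the point $t^\nu$. We write $\fL_\nu$ for the cotangent Lie algebra at this point. Since $\W_\nu$ is a Poisson quotient of $G_1[[t^{-1}]]$ by a finite dimensional subgroup \cite[\S2]{KWWY}, $\fL_\nu$ is a graded subalgebra of finite codimension in $\fg[t]$. Functions of degree $r$ correspond to $\fg\,t^{r-1}$. The weight zero part of $\fL_\nu$ is $\fh[t]$, and \eqref{eq:relations} gives
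\begin{equation}\label{eq:linear}
[E_i(f),F_i(g)]=h_i\,t^{\langle\nu,\al_i\rangle}fg\quad\text{in }\fL_\nu.
\end{equation}

\subsection{The GKLO homomorphism}
Fix $\la\ge\mu$ and an orientation of the Dynkin diagram, and put $X=\oW^\la_\mu$. The GKLO homomorphism \cite{GKLO,KWWY,BFN,NW} maps $Y_\mu\otimes\cO(S)$ to $D\otimes\cO(S)$, where $D$ is an algebra of $\hbar$-difference operators. We write $Y^\la_\mu$ for its image, and $\Psi_\bc\colon Y_\mu\to Y^\la_\mu(\bc)$ for the specialization at $\bc$. We need explicit formulas only modulo $\hbar$. We have
\[
D/\hbar D=\C[z_{ik},\,b_{ik}^{\pm1},\,(z_{ik}-z_{il})^{-1}],\qquad \{z_{ik},b_{ik}\}=d_ib_{ik},
\]
where $1\le k,l\le m_i$, $k\neq l$, and the other brackets of generators vanish. Put
\[
Z_i(u)=\prod_k(u-z_{ik}),\qquad M_i^+=\prod_{j\to i}Z_j^{-a_{ji}},\qquad M_i^-=\prod_{j\leftarrow i}Z_j^{-a_{ji}}.
\]
With a suitable normalization of the $b_{ik}$, the classical GKLO map $\psi_\bc$ is
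\begin{equation}\label{eq:GKLO}
\begin{gathered}
H_i(u)\mapsto C_i(u)\prod_{j\in I}Z_j(u)^{-a_{ji}},\\
E_i(f)\mapsto\sum_k\frac{fM_i^+}{Z_i'}(z_{ik})\,b_{ik},\qquad
F_i(f)\mapsto-\frac1{d_i}\sum_k\frac{fC_iM_i^-}{Z_i'}(z_{ik})\,b_{ik}^{-1}.
\end{gathered}
\end{equation}
Let $B$ be the affine space of tuples $(Z_i)$ of monic polynomials of degrees $m_i$. We collect the known results that we use.

\begin{theorem}\label{th:known}\mbox{}
\begin{enumerate}
\item The algebra $Y^\la_\mu$ is flat over $\cO(S)[\hbar]$. Its fibre at $\hbar=0$, $\bc=0$ is $\cO(X)$, which embeds in $D/\hbar D$, and $\psi:=\psi_0$ is the restriction map $P_\mu\to\cO(X)$. The polynomials $Z_i$ define a flat morphism $\varpi\colon X\to B$.
\item The variety $X$ is irreducible, normal and Cohen-Macaulay, of dimension $2\sum m_i$. Its symplectic leaves are the open strata $\W^\nu_\mu\subset\oW^\nu_\mu$, for dominant $\nu$ with $\mu\le\nu\le\la$.
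\item The variety $\oZ=\oW^0_{\mu-\la}$ is smooth and symplectic. The map $g\mapsto gB_-$ identifies it with the open zastava space of based maps $\mathbb P^1\to G/B_-$ of degree $\la-\mu$.
\item For fixed $\mu$, the ideals of the slices $\oW^\la_\mu$ in $P_\mu$ have zero intersection.
\end{enumerate}
\end{theorem}

Part (1) comes from the identification of $Y^\la_\mu$ with a quantized Coulomb branch: see \cite[Appendix B]{BFN}, \cite{We} and \cite[Theorems 4.1 and 5.8]{NW}. These references use the roots of the $C_i$ as parameters, which is a faithfully flat base change. For (2) and (3) see \cite[\S2]{BFN}, \cite{MW} and \cite{Zh}, and for (4) see \cite[\S2]{KPW}.

For a component $K$ of $J$, let $\partial_K=\sum_{i\in K}\sum_k\partial/\partial z_{ik}$, a locally nilpotent derivation of $D$. The GKLO formulas are compatible with translation, so $\exp(s\partial_K)$ carries $Y^\la_\mu(\bc)$ to the algebra in which $C_i(u)$ is replaced by $C_i(u+s)$ for $i\in K$. In particular, $\partial_K$ preserves $Y^\la_\mu$ when $K$ is unframed, and these derivations form a basis of $\fz_0$. Note also that the subalgebra $Y^\la_\mu(\bc)\subset D$ does not depend on the $C_i$ with $i\notin J$.

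We regard a tangent vector $v\in S$ as a tuple of polynomials $v_i$ of degree less than $\la_i$. It defines a first order deformation $X_{\ep v}$ of $X$, and we write $\psi_{\ep v}=\psi+\ep\dot\psi_v$. Let $v_K$ be the vector with $v_i=-\la_iu^{\la_i-1}$ for $i\in K$ and $v_i=0$ otherwise. When $J=I$, translation invariance reads
\begin{equation}\label{eq:translate}
\psi\tau_K=\dot\psi_{v_K}+\partial_K\psi .
\end{equation}

\section{Poisson deformations of slices}

\subsection{Two copies of the zastava space}
Setting $C_i=1$ in \eqref{eq:GKLO} realizes $\cO(\oZ)$ inside $D/\hbar D$. Comparing Poisson generators, we get an inclusion $\cO(X)\subset\cO(\oZ)$ which fixes $Z_i$ and $E_i(f)$ and sends $F_i(f)$ to $F_i(C_if)$. If instead we use the coordinates
\begin{equation}\label{eq:glue}
b^-_{ik}=b_{ik}/C_i(z_{ik})
\end{equation}
on $\oZ$, we get a second inclusion, with the roles of $E$ and $F$ exchanged. Let $\iota_\pm\colon\oZ\to X$ be the corresponding Poisson maps. Both constructions also make sense for $X_{\ep v}$. Put $q=\prod_iZ_i(0)^{\la_i}$.

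\begin{lemma}\label{le:two}
The maps $\iota_\pm$ are open embeddings. If $U_\pm$ are their images, then $U_+\cup U_-$ is big in $X$, and $U:=U_+\cap U_-$ is the locus $q\ne0$. The components of $U_+\smallsetminus U$ are the divisors $Z_i(0)=0$, for $i\in J$ with $\la_i>0$.
\end{lemma}

\begin{proof}
Where $q\neq0$, the polynomial $C_i=u^{\la_i}$ is invertible modulo $Z_i$, so both maps are isomorphisms there. By Theorem \ref{th:known}(3), a point of $\oZ$ is determined by the values of $P^>$, and hence $\iota_+$ is injective. By transposition the same holds for $P^<$ and $\iota_-$. Zariski's main theorem now shows that they are open embeddings.

Restrict to the part of $B$ where all the $z_{ik}$ are distinct, and order the roots. Then
\begin{equation}\label{eq:local}
\text{$\cO(X)$ is generated over the functions of $z$ by the $b_{ik}$ and $z_{ik}^{\la_i}b_{ik}^{-1}$.}
\end{equation}
Indeed, these elements belong to the algebra by Lagrange interpolation, and they generate a Poisson algebra containing the elements \eqref{eq:GKLO}. The set $U_+$ is obtained by inverting all the $b_{ik}$, and $U_-$ by inverting all the $z_{ik}^{\la_i}b_{ik}^{-1}$. As $\varpi$ is flat, every component of the divisor $q=0$ dominates a hyperplane $Z_i(0)=0$. Over a general point of this hyperplane exactly one $z_{ik}$ vanishes, and the remaining assertions can be read off from \eqref{eq:local}.
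\end{proof}

\subsection{Cohomology of the zastava space}
Let $V$ be the variety of tuples $(Z_i,R_i)_{i\in J}$, where $R_i$ is a unit in $\C[u]/(Z_i)$, and put $b_{ik}=R_i(z_{ik})$. This is a product of spaces of based maps $\mathbb P^1\to\mathbb P^1$, and our bracket makes it symplectic. The generators of $\cO(\oZ)$ are regular on $V$, since
\begin{equation}\label{eq:toda}
E_i(f)=\Res fM_i^+R_i/Z_i,\qquad F_i(f)=-d_i^{-1}\Res fM_i^-R_i^{-1}/Z_i,
\end{equation}
where $R_i^{-1}$ is the inverse modulo $Z_i$. The resulting map $V\to\oZ$ is birational and Poisson, hence \'etale, hence an open embedding. The opposite orientation gives a second open subset $V'\subset\oZ$, with coordinates $b'_{ik}=(M_i^+/M_i^-)(z_{ik})\,b_{ik}$. For $i\in J$ and for a component $K$ of $J$, put
\[
\vartheta_i=d\log\prod_kb_{ik},\qquad \vartheta_K=\sum_{i\in K}d_i^{-1}\vartheta_i .
\]
The form $\vartheta_K$ corresponds to the vector field $-\partial_K$, so it is regular on $\oZ$.

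\begin{lemma}\label{le:zastava}
The subset $V\cup V'$ is big in $\oZ$. The $\vartheta_K$ form a basis of $H^1(\oZ)$, and $H^2(\oZ)=\La^2H^1(\oZ)$.
\end{lemma}

\begin{proof}
For an edge $\gamma=(j\to i)$ of $J$, let $\rho_\gamma$ be the resultant of $Z_i$ and $Z_j$. By \eqref{eq:toda} we have $V=\oZ$ wherever all the $\rho_\gamma$ are non-zero. The zastava space of degree $\al_i^\vee+\al_j^\vee$ is $\operatorname{Spec}\C[z_i,w^{\pm1},x,y]$, with $z_i-z_j=xy$; see \cite[\S5]{BDF} and \cite[\S3]{NW}. By factorization of zastava spaces and flatness of $\varpi$, the divisor $\rho_\gamma=0$ in $\oZ$ therefore has at most two components. Each of $V,V'$ is smooth over $B$ with connected fibres, so it meets exactly one of them. These components are different, because $\prod_kM_i^+(z_{ik})b_{ik}$ vanishes on only one. Thus $V\cup V'$ is big, and $\oZ\smallsetminus V$ contains exactly one divisor $D_\gamma$ for each edge.

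The space of based maps $\mathbb P^1\to\mathbb P^1$ of positive degree has the rational cohomology of a circle \cite{CCMM}. So $H^*(V)$ is the exterior algebra on the $\vartheta_i$. We have $\vartheta_k=\vartheta'_k+\sum_\gamma n_\gamma(\vartheta_k)\,d\log\rho_\gamma$, where for $\gamma=(j\to i)$ the functional $n_\gamma$ sends $\vartheta_i$ to $a_{ji}$, sends $\vartheta_j$ to $-a_{ij}$, and kills the other generators. After discarding a subset of codimension two, the Gysin sequence is
\[
0\to H^1(\oZ)\to H^1(V)\xrightarrow{(n_\gamma)}\bigoplus_\gamma\C\to H^2(\oZ)\to H^2(V)\to\bigoplus_\gamma H^1(D_\gamma).
\]
Since $J$ is a forest, the $n_\gamma$ are linearly independent, and the $\vartheta_K$ form a basis of their common kernel. This determines $H^1(\oZ)$ and shows that $H^2(\oZ)$ injects into $H^2(V)$.

A general fibre of $\varpi$ on $D_\gamma$ is a torus, on which the classes $\vartheta'_k$ are independent. On this torus the residue of a class in $H^2(V)$ is its contraction with $n_\gamma$. So a class coming from $\oZ$ is killed by all these contractions, and lies in $\La^2H^1(\oZ)$. The opposite inclusion is clear.
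\end{proof}

\subsection{The Kodaira-Spencer map}
Define a linear map $\kappa\colon S\oplus\La^2\fz_0\to\PD(\cO(X))$ by sending $v$ to $X_{\ep v}$, and $\Theta$ to the deformed bracket $\{\,,\}+\ep\Theta$.

\begin{theorem}\label{th:KS}\mbox{}
\begin{enumerate}
\item The map $\kappa$ is surjective. Its kernel is spanned by the $v_K$ and the vectors supported outside $J$. Thus $\PD(\cO(X))\cong S_0\oplus\La^2\fz_0$.
\item Every Poisson derivation of $\cO(X)$ lies in $\fz_0+\ad\cO(X)$. If $\fz_0=0$, then $H^1(X^{\rm reg})=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\vartheta_K^\pm$ be the copy of $\vartheta_K$ on $U_\pm$. For $v\in S$, consider the closed $1$-form
\[
\eta_v=\sum_{i,k}d_i^{-1}v_i(z_{ik})\,z_{ik}^{-\la_i}\,dz_{ik}
\]
on $U$. From \eqref{eq:glue}, Lemmas \ref{le:two} and \ref{le:zastava}, and the Gysin sequence, we get
\begin{equation}\label{eq:H1}
\vartheta_K^--\vartheta_K^+=\eta_{v_K},\qquad H^1(U)=\bigoplus_K\C\vartheta_K^+\oplus\bigoplus_{i\in J,\ \la_i>0}\C\,d\log Z_i(0).
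\end{equation}
So $\vartheta_K^+=\vartheta_K^-$ if $K$ is unframed, and otherwise these two classes are independent. Hence $H^1(U_+)\cap H^1(U_-)$ is spanned by the unframed $\vartheta_K$. By Mayer-Vietoris, this intersection is $H^1(U_+\cup U_-)=H^1(X^{\rm reg})$. It also follows that a Poisson derivation, corrected by an element of $\fz_0$, has Hamiltonians on $U_+$ and $U_-$. They differ by a constant on $U$, so they give a Hamiltonian on $X$ by normality. This proves (2).

Now take a first order deformation of $X$. Its restrictions to $U_\pm$ have classes $\sum_{K<L}\theta^\pm_{KL}\,\vartheta^\pm_K\wedge\vartheta^\pm_L$, which agree on $U$. The variety $U$ is a product over the components of $J$, so the K\"unneth formula gives $\theta^+_{KL}\,\vartheta^+_K\otimes\vartheta^+_L=\theta^-_{KL}\,\vartheta^-_K\otimes\vartheta^-_L$. Therefore $\theta^+_{KL}=\theta^-_{KL}$, and this number vanishes unless $K$ and $L$ are both unframed. After subtracting some $\kappa(\Theta)$, we may assume that the deformation is trivial on $U_+$ and on $U_-$.

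Two such trivializations differ by a closed $1$-form $\eta$ on $U$, well defined up to closed forms on $U_+$ and $U_-$. This class determines the deformation, since by normality the deformed algebra is its own algebra of sections over $U_+\cup U_-$. By \eqref{eq:glue}, the class of $X_{\ep v}$ is $\eta_v$, with a suitable sign convention. Using \eqref{eq:H1}, we may subtract some $\kappa(v)$ with $v_i\in\C u^{\la_i-1}$ and assume that $\eta=df$. Let $[f]$ be the image of $f$ in
\[
\mathcal H=\cO(U)/\bigl(\cO(U_+)+\cO(U_-)\bigr)=H^2_{X\smallsetminus(U_+\cup U_-)}(X,\cO).
\]
Every $g\in\cO(X)$ lifts to the deformation, which means that $\{g,[f]\}=0$. We call such an element of $\mathcal H$ central. The functions
\[
p_{ir}=\sum_kz_{ik}^{-r}\qquad(i\in J,\ 1\le r<\la_i)
\]
give central elements, since $dp_{ir}=\eta_v$ with $v_i=-rd_iu^{\la_i-r-1}$. We claim that they form a basis of the central elements. This will prove that $\kappa$ is surjective.

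Localize at the generic point of the hyperplane $Z_i(0)=0$, order the roots, and let $R$ be the local ring of the hyperplane $z:=z_{i1}=0$. By \eqref{eq:local}, the module $\mathcal H$ becomes
\[
\bigoplus_{n=(n_{jk})}\Bigl(R[z^{-1}]\big/z^{-\la_i\max(n_{i1},0)}R\Bigr)\,b^n,
\]
and central elements stay central under this \'etale base change. Commuting with the $z_{jk}$ forces $n=0$. The element is then a polar part $\sum_{r\ge1}f_rz^{-r}$, with $f_r$ rational in the other $z_{jk}$. Commuting with the other $b_{jk}$ makes the $f_r$ constant, and commuting with $b_{i1}$ gives $f_r=0$ for $r\ge\la_i$. So there is a unique combination of the $p_{ir}$ which agrees with a given central element in all these localizations.

The annihilator of the difference is a Poisson ideal, so its support is a union of leaves in $X\smallsetminus(U_+\cup U_-)$. A leaf of codimension two has the form $\W_\mu^{\la-\al_i^\vee}$, and by the formula for $H_j(u)$ it dominates the hyperplane $Z_i(0)=0$. Hence the support has codimension at least four. As $X$ is Cohen-Macaulay, a second local cohomology group along a subset of codimension at least two has no non-zero element supported in codimension at least three. The claim follows.

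Finally, suppose that $\kappa(v,\Theta)=0$. Restriction to $U_+$ gives $\Theta=0$, so $\eta_v$ is a difference of closed forms on $U_+$ and $U_-$. By \eqref{eq:H1} the $v_K$ lie in the kernel, and after subtracting a combination of them we have $\eta_v=d(f_+-f_-)$ with $f_\pm\in\cO(U_\pm)$. Then $\eta_v$ has no residues, and the independence of the $[p_{ir}]$ gives $v_i=0$ for all $i\in J$.
\end{proof}

\section{Poisson cohomology of \texorpdfstring{$\W_\mu$}{W}}

In this section we write $P=P_\mu$ and prove the following result.

\begin{theorem}\label{th:HP}
For every coweight $\mu$ and for $k\le2$, the map $\La^k\fz\to\HP^k(P_\mu)$ is an isomorphism.
\end{theorem}

A Casimir function is constant on each slice, so the case $k=0$ follows from Theorem \ref{th:known}(4). For injectivity, evaluate a cochain on functions $a(p)$ and restrict it to $T_1[[t^{-1}]]t^\mu$. This kills all coboundaries, because $\{a(p),P\}$ vanishes on that locus. It is injective on $\La^k\fz$, because $\tau_K\,a(h_it)$ equals $a(h_i)$ for $i\in K$ and zero otherwise. It remains to prove surjectivity for $k=1,2$.

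\subsection{Product charts}
Put $e_i=E_i(1)$ and $f_i=F_i(1)$. By \cite[Theorem 1.2]{KPW}, the multiplication map gives a Poisson isomorphism
\begin{equation}\label{eq:KPW}
T^*\C^\times\times\W_{\mu+\al_i^\vee}\xrightarrow{\ \sim\ }\{e_i\ne0\}\subset\W_\mu,
\end{equation}
which restricts to an isomorphism from $T^*\C^\times\times\oW^\la_{\mu+\al_i^\vee}$ to $X\cap\{e_i\ne0\}$. Here $T^*\C^\times=\oW^0_{-\al_i^\vee}$, and $e_i$ is a coordinate on $\C^\times$. The map takes the product in $G((t^{-1}))$ and returns it to $\W_\mu$ using $N[t]$ on the left and $N_-[t]$ on the right. By transposition there is a similar isomorphism for $f_i$.

Iterating along a sequence of $r=\sum m_i$ simple coroots with sum $\la-\mu$, we obtain an open subscheme
\[
\T\times\W_\la\subset\W_\mu,\qquad \T=(T^*\C^\times)^r,
\]
which meets $X$ in $\T\times\{t^\la\}$. We call it a {\bf chart}, and a {\bf left chart} if only the maps \eqref{eq:KPW} were used. In a product $g_1g_2$, the first Gauss factor depends only on $g_1$ and the first Gauss factor of $g_2$. The same is true of the ratio of the torus factors of $g_1g_2$ and $g_2$. So on a left chart
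\begin{equation}\label{eq:left}
a(p)\in1\otimes a(p)+\cO(\T)\otimes P^>.
\end{equation}

Let $\sigma_1,\dots,\sigma_r$ be the vector fields corresponding to the standard logarithmic $1$-forms on $\T$. The de Rham complex of $\T$ is homotopy equivalent to its finite dimensional cohomology. This gives the K\"unneth formula
\begin{equation}\label{eq:kunneth}
\HP^*\bigl(\cO(\T)\otimes P_\la;\,\cO(\T)\otimes M\bigr)=\La^*(\sigma_1,\dots,\sigma_r)\otimes\HP^*(P_\la;M),
\end{equation}
and likewise for the intermediate stages of a chart.

\begin{lemma}\label{le:cover}
If all $\la_i>0$, then the charts cover a big open subset of $X$.
\end{lemma}

\begin{proof}
By induction on $r$, it is enough to show that $e_i$ and $f_i$ do not both vanish on a prime divisor of $X$ when $m_i>0$. By Lemmas \ref{le:two} and \ref{le:zastava}, we can check this on the copies of $V$ and $V'$ in $U_\pm$. There, up to scalars, $e_i=\Res LR_i/Z_i$ and $f_i=\Res L'R_i^{-1}/Z_i$. Here $LL'=u^{\la_i}\prod_{j\ne i}Z_j^{-a_{ji}}$, and each of the displayed factors occurs in just one of $L$ and $L'$.

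A divisor which does not dominate $B$ is the preimage of a divisor in $B$. If $e_i$ and $f_i$ vanish on a whole fibre, then $Z_i$ divides both $L$ and $L'$, and this happens only in codimension at least two. On a general fibre we have $e_i=\sum_kx_kb_{ik}$ and $f_i=\sum_ky_kb_{ik}^{-1}$, with non-zero coefficients. These Laurent polynomials have a common factor only if $m_i=2$ and $x_1y_1=x_2y_2$. That would mean $LL'(z_{i1})=LL'(z_{i2})$, which fails at a general point since $LL'$ is not constant.
\end{proof}

\subsection{Moving a slice inside \texorpdfstring{$\W_\mu$}{W}}
Let $\cI=\ker\psi$ be the ideal of $X$, and put $\fL=\fL_\la$. On any chart we have $\cI/\cI^2=\cO(\T)\otimes\fL$. Let $\cN$ be the space of $P$-linear maps $\nu\colon\cI\to\cO(X)$ such that $\nu\{g,b\}=\{g,\nu b\}$ for $g\in P$ and $b\in\cI$. Since $X_{\ep v}$ is flat, the map $\psi_{\ep v}$ sends $\cI$ to $\ep\,\cO(X)$, and so $\nu_v:=\dot\psi_v|_\cI$ belongs to $\cN$.

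\begin{lemma}\label{le:normal}
The map $v\mapsto\nu_v$ is an isomorphism $S\to\cN$. On every chart, restriction to $\fL$ identifies $\cN$ with $(\fL/[\fL,\fL])^*$.
\end{lemma}

\begin{proof}
An element $\nu\in\cN$ is determined by its values on $\fL$. These commute with $\cO(\T)$, so they are constants, and then $\nu$ kills $[\fL,\fL]$. The subspace $[\fL,\fL]$ contains all non-zero weight spaces and, by \eqref{eq:linear}, each $h_it^{\la_i}\C[t]$. So its codimension is at most $\sum\la_i=\dim S$.

It remains to show that $\nu_v=0$ implies $v=0$. In this case $\dot\psi_v$ factors through a derivation $\cO(X)\to D/\hbar D$. Applying it to $\log H_i(u)$, we find that $v_i(u)/u^{\la_i}$ is a linear combination of the $(u-z_{jk})^{-1}$. It has no pole at $u=0$, so $v_i=0$.
\end{proof}

Call $\la$ {\bf large} if $\la_i\ge3$ and $m_i\ge2$ for all $i\in I$. In this case $J=I$ and $\fz_0=0$. Every slice in $\W_\mu$ is contained in one with large $\la$.

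\begin{proposition}\label{pr:one}
If $\la$ is large, then every Poisson derivation $\delta\colon P\to\cO(X)$ has the form $\psi\circ(\tau+\ad f)$ with $\tau\in\fz$ and $f\in P$.
\end{proposition}

\begin{proof}
By Lemma \ref{le:normal}, $\delta|_\cI=\nu_v$ for some $v$. The surjections $\psi+\ep\delta\colon P[\ep]\to\cO(X)[\ep]$ and $\psi_{\ep v}\colon P[\ep]\to\cO(X_{\ep v})$ then have the same kernel, so $\kappa(v)=0$. By Theorem \ref{th:KS}(1) and \eqref{eq:translate}, there is $\tau\in\fz$ such that $\delta-\psi\tau$ kills $\cI$. Now apply Theorem \ref{th:KS}(2).
\end{proof}

\subsection{Approximation by slices}
For dominant $\mu$, a cohomology class is detected in bounded degree.

\begin{lemma}\label{le:finite}
Let $\mu$ be dominant. There is an integer $n_0$ such that every $1$- or $2$-cocycle on $P$ which vanishes on homogeneous arguments of total degree at most $n_0$ is a coboundary.
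\end{lemma}

\begin{proof}
By \eqref{eq:relations}, $P$ is finitely generated as a Poisson algebra, which settles the case of $1$-cocycles.

Let $\fL_+=\fL_\mu\cap t\fg[t]$, and choose $l\geq 1$ with $\mathfrak k=t^l\fg[t]\subset\fL_+$. We first show that every $H_j(\mathfrak k)$ is finite dimensional. This holds for $t\fg[t]$ by Garland-Lepowsky \cite{GL}. Put $\mathfrak q=t\fg[t]/\mathfrak k$. By induction on $j$ and the Hochschild-Serre spectral sequence, $H_0(\mathfrak q,H_j(\mathfrak k))$ is finite dimensional. So the graded $U(\mathfrak q)$-module $H_j(\mathfrak k)$ is finitely generated. Now $\mathfrak q$ has a basis of elements $xt^s$ with $x\in\fg$ nilpotent, and these act nilpotently on $\La^j\mathfrak k$. The PBW theorem gives the assertion. A second use of the spectral sequence shows that $H_1(\fL_+)$ and $H_2(\fL_+)$ are finite dimensional. Take $n_0$ larger than all the degrees in which they occur, plus two.

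Suppose that a $2$-cocycle $\phi$ vanishes in total degree at most $n$, where $n\ge n_0$. By the Leibniz rule, in total degree $n+1$ it factors through $\La^2\fL_\mu$. The cocycle identity shows that its restriction to $\La^2\fL_+$ in this degree is a Lie algebra cocycle with trivial coefficients. By the choice of $n_0$, this restriction is a coboundary. So there is a derivation $\xi_n$, vanishing on all polynomial generators of degree other than $n$, such that $\phi'=\phi-d\xi_n$ vanishes on pairs of total degree $n+1$ with both entries of degree at least $2$. It still vanishes in total degree at most $n$.

For such a pair $g,g'$ and for $g''$ of degree one, the cocycle identity gives $\phi'(g'',\{g,g'\})=0$. These brackets span the part of $\fL_\mu$ coming from functions of degree $n$, again by the choice of $n_0$. So $\phi'$ vanishes in total degree $n+1$. Continuing in this way, we get $\phi=d\sum_n\xi_n$, and the sum is finite on each element of $P$.
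\end{proof}

\begin{corollary}\label{co:approx}
Let $\mu$ be dominant and $k\in\{1,2\}$. Suppose that for every $k$-cocycle $\phi$ on $P$ and every large $\la$, there is $\Theta\in\La^k\fz$ such that $\psi\circ(\phi-\Theta)$ is a coboundary. Then $\HP^k(P)=\La^k\fz$. In particular, $\HP^1(P_\mu)=\fz$ for dominant $\mu$.
\end{corollary}

\begin{proof}
Only finitely many homogeneous components of $\phi$ are non-zero in total degree at most $n_0$, and the sum of the others is a coboundary by Lemma \ref{le:finite}. So we may assume that $\phi$ is homogeneous, say of degree $s$. By Theorem \ref{th:known}(4), we can choose a large $\la$ such that $\psi$ is injective in degrees at most $n_0+s$. Since $P$ is a polynomial ring, cochains with values in $\cO(X)$ lift to $P$. Thus $\psi(\phi-\Theta-d\xi)=0$, and we may take all three terms homogeneous of degree $s$. Lemma \ref{le:finite} applies to $\phi-\Theta-d\xi$. The last assertion follows from Proposition \ref{pr:one}.
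\end{proof}

\subsection{Slices persist under deformation}
The next proposition is the main step. With Corollary \ref{co:approx}, it proves Theorem \ref{th:HP} for dominant $\mu$.

\begin{proposition}\label{pr:two}
Let $\mu$ be arbitrary and $\la$ large. For every $2$-cocycle $\phi$ on $P$, there is $\Theta\in\La^2\fz$ such that $\psi\circ(\phi-\Theta)$ is zero in $\HP^2(P;\cO(X))$.
\end{proposition}

\begin{proof}
By \eqref{eq:kunneth} and Corollary \ref{co:approx}, on each chart we can write
\begin{equation}\label{eq:split}
\phi=d\xi+\phi_0+\sum_k\sigma_k\wedge\delta_k+\sum_{k<l}s_{kl}\,\sigma_k\wedge\sigma_l,
\end{equation}
where $\phi_0$ is a $2$-cocycle on $P_\la$, the $\delta_k\in\fz$ act on $P_\la$, and $s_{kl}\in\C$. The action of $T$ on $P_\la$ is Hamiltonian, so by Cartan's homotopy formula we may take $\phi_0$ of weight zero. Its value at $t^\la$ is a Lie algebra $2$-cocycle $\chi$ on $\fL$. At a point $x\in X$ of the chart, $\phi$ restricts to a cocycle on the conormal Lie algebra $\cI\otimes_P\C_x\cong\fL$, and by \eqref{eq:split} this cocycle is cohomologous to $\chi$. Any two charts meet in $X$. So if $\chi$ is a coboundary for one chart, it is a coboundary for all of them.

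Let $\omega$ be the restriction of $\chi$ to $\fh[t]$. For a component $K$ of $I$, define $\la_K\in\fh^*$ by $\la_K(h_i)=\la_i$ for $i\in K$ and $\la_K(h_i)=0$ otherwise.

\smallskip
\noindent{\it Step 1: the form $\omega$ is the same for all left charts.}
By \eqref{eq:GKLO}, the differential of $a(p)|_X$ is $\sum_{i,k}d_i^{-1}\al_i(p)(z_{ik})\,dz_{ik}$. Let $x\in X$ be general, let $Q$ be the value of $\prod_iZ_i$ at $x$, and let $p,p'\in\fh\otimes Q\C[t]$. Then the differentials of $a(p)$ and $a(p')$ at $x$ are conormal to $X$. Hence on this commuting pair, all terms of \eqref{eq:split} other than $\phi_0$ vanish at $x$. Since $\chi$ has weight zero, \eqref{eq:left} gives
\begin{equation}\label{eq:intrinsic}
\phi\bigl(a(p),a(p')\bigr)(x)=\omega(p,p').
\end{equation}
As $x$ ranges over any dense open set, the polynomials $Q(t_1)Q(t_2)$ have no common zero. They generate the unit ideal of $\C[t_1,t_2]$, so \eqref{eq:intrinsic} determines $\omega$.

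By \eqref{eq:translate}, we also have $\tau_K(a(p))(x)=-\la_K(p(0))$. So the form attached to the cocycle $\tau_K\wedge\tau_L$ is $(\la_K\wedge\la_L)(p(0),p'(0))$.

\smallskip
\noindent{\it Step 2: computation of $\omega$.}
Fix $i\in I$ and take a left chart whose last coroot is $\al_i^\vee$. Applying the K\"unneth formula to the first $r-1$ steps produces a cocycle $\phi_1$ on $P_{\la-\al_i^\vee}$. On the locus $e_i\ne0$ it has the form
\[
\phi_1=d\xi_1+\phi_0+\sigma\wedge\delta,\qquad \sigma=e_i^{-1}\ad e_i,\quad\delta\in\fz.
\]
Put $n=\la_i$ and $\Sigma=\oW^\la_{\la-\al_i^\vee}$. By \eqref{eq:GKLO}, $\Sigma$ is the Kleinian surface with coordinate ring $\C[z,b,z^nb^{-1}]$, and on it $E_i(f)=f(z)b$ and $H_i(u)=u^n/(u-z)^2$. For $g\in\cO(\Sigma)$, let $\tr g$ be the coefficient of $z^{n-2}b^0$. This functional kills all brackets, since the $b^0$-terms of brackets are derivatives of polynomials divisible by $z^n$. Therefore $\beta=\tr\circ\,\phi_1|_\Sigma$ is a $2$-cocycle with trivial coefficients on the Lie algebra $P_{\la-\al_i^\vee}$.

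Put $\mathsf H_s=\Res u^sH_i(u)$ for $s\ge0$. For $h\in\fh$, the cocycle identity and \eqref{eq:relations} give
\[
\beta\bigl(a(ht^l),\mathsf H_{k+s}\bigr)=\al_i(h)\Bigl(\beta\bigl(E_i(t^{k+l}),F_i(t^s)\bigr)-\beta\bigl(E_i(t^k),F_i(t^{s+l})\bigr)\Bigr).
\]
Let $h'=h_i/2d_i$. Writing the right side as a telescoping sum, we obtain
\begin{equation}\label{eq:telescope}
\beta\bigl(a(ht^l),\mathsf H_s\bigr)=l\,\al_i(h)\,\beta\bigl(a(h't),\mathsf H_{l+s-1}\bigr)\qquad(l,s\ge0),
\end{equation}
where the right side is zero if $l=0$.

We now evaluate the left side in terms of $\omega$. The restriction of $a(p)$ to $\Sigma$ is a function of $z$, so $d\xi_1(a(p),a(p'))$ has no $b^0$-term there. Also $\sigma(a(p))=-\al_i(p)(z)$ on $\Sigma$. By \eqref{eq:left}, $\delta(a(p))=-\theta(p(0))$ on $\Sigma$, for some $\theta$ in the span of the $\la_K$. Thus the $b^0$-term of $\phi_1(a(p),a(p'))|_\Sigma$ is
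\[
\omega(p,p')+\al_i(p)(z)\,\theta(p'(0))-\al_i(p')(z)\,\theta(p(0)).
\]
Moreover, expanding $(u^sH_i(u))_+$ shows that along $\Sigma$
\[
d\mathsf H_s=\sum_{j=0}^{n+s-2}(j+1)z^j\,da\bigl(h_it^{n+s-2-j}\bigr).
\]
Taking the coefficient of $z^{n-2}$, we find
\begin{equation}\label{eq:beta}
\frac{\beta\bigl(a(ht^l),\mathsf H_s\bigr)}{n-1}=\omega(ht^l,h_it^s)+\delta_{l0}\delta_{s0}\bigl(\al_i(h)\theta(h_i)-nd_i\,\theta(h)\bigr).
\end{equation}

If $l+s>0$, then \eqref{eq:telescope} and \eqref{eq:beta} give $\omega(ht^l,h_it^s)=l\,\al_i(h)\,\omega(h't,h_it^{l+s-1})$. Put $h=h'$ and add the same equation with $l$ and $s$ exchanged. By antisymmetry, $(l+s)\,\omega(h't,h_it^{l+s-1})=0$. Hence $\omega(ht^l,h_it^s)=0$.

If $l=s=0$, they give $\omega(h,h_i)=nd_i\theta(h)-\al_i(h)\theta(h_i)$. Putting $h=h_i$ yields $(n-2)\theta(h_i)=0$. Since $n\ge3$, the functional $\omega(-,h_i)$ on $\fh$ equals $nd_i\theta$, which lies in the span of the $\la_K$.

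This holds for every $i$. So $\omega$ factors through evaluation at $t=0$ and is a combination of the $\la_K\wedge\la_L$. By Step 1, we can subtract an element $\Theta\in\La^2\fz$ from $\phi$ and assume that $\omega=0$.

\smallskip
\noindent{\it Step 3: the cocycle $\chi$ is a coboundary.}
We may work in a left chart. As $\omega=0$, the cocycle identity gives $\chi(E_i(tf),F_i(g))=\chi(E_i(f),F_i(tg))$. By \eqref{eq:linear}, there is a functional $\ell$ of weight zero on $\fL$ such that $\chi-\ell([\,,])$ vanishes on all pairs $E_i(f),F_i(g)$. For weight reasons, the radical of this cocycle contains $\fh[t]$ and all the $E_i(f)$ and $F_i(f)$. The radical is a subalgebra, so it is all of $\fL$.

\smallskip
\noindent{\it Step 4: the ideal $\cI$ deforms.}
By Step 3, on every chart we can change $\xi$ so that $\phi_0$ vanishes at $t^\la$. Put $\nu=\psi\xi|_\cI$, which takes values in $\cO(\T)$. Let $\nu_1,\nu_2,\dots$ be a basis of $\cN$. By Lemma \ref{le:normal}, each $\psi\delta_k|_\cI$ belongs to $\cN$. So for $g\in P$ and $b\in\cI$, equation \eqref{eq:split} becomes
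\begin{equation}\label{eq:nu}
\psi\phi(g,b)=\{g,\nu b\}-\nu\{g,b\}+\sum_j\zeta_j(g)\,\nu_j(b),
\end{equation}
where each $\zeta_j$ is a constant linear combination of the $\sigma_k$.

Let $\nu'$ and $\zeta'_j$ come from a second chart. Taking $g\in\cI$, we see that $\nu-\nu'$ kills $\{\cI,\cI\}$. By Lemma \ref{le:normal}, $\nu-\nu'=\sum_jg_j\nu_j$ for functions $g_j$ on the overlap. Then \eqref{eq:nu} gives $\zeta_j-\zeta_j'=\ad g_j$. So the de Rham classes of the $\zeta_j$ agree on overlaps.

On a smooth variety, restriction to a dense open set is injective on $H^1$. By Mayer-Vietoris, these classes therefore glue to a class on the part of $X$ covered by the charts. This class is zero by Lemma \ref{le:cover} and Theorem \ref{th:KS}(2). Hence all the $\zeta_j$ vanish and the $g_j$ are constant. It follows that $\nu$ is regular on every chart, so it takes values in $\cO(X)$ by normality.

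Let $P_\phi$ be $P[\ep]$ with the bracket $\{\,,\}+\ep\phi$. Equation \eqref{eq:nu} now says that
\[
\{\,b+\ep g: b\in\cI,\ \psi(g)=-\nu(b)\,\}
\]
is a Poisson ideal of $P_\phi$. The quotient is a flat deformation of $\cO(X)$, so by Theorem \ref{th:KS}(1) it is isomorphic to some $\cO(X_{\ep v})$. The resulting map $P_\phi\to\cO(X_{\ep v})$ has the form $\psi_{\ep v}+\ep\xi'$, for a derivation $\xi'\colon P\to\cO(X)$. Its compatibility with brackets says exactly that $\psi\phi=d\xi'$.
\end{proof}

\subsection{Non-dominant coweights}
We descend from dominant coweights one simple coroot at a time. Fix $i\in I$, and put $e=e_i$ and $\sigma=e^{-1}\ad e$. Since $e$ is one of the variables of the polynomial ring $P$, we can speak of the order of a pole along $e=0$.

\begin{lemma}\label{le:pole}
Let $\xi\colon P\to P[e^{-1}]$ be a derivation such that $d\xi$ takes values in $P$. Then $\xi-\ad f-s\sigma$ takes values in $P$, for some $f\in P[e^{-1}]$ and $s\in\C$.
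\end{lemma}

\begin{proof}
As $P$ has infinitely many variables, we must first bound the poles of $\xi$. Choose a large $\la$. Since $m_i\ge2$, the function $e$ vanishes on a divisor in $X$, and by Lemma \ref{le:cover} this divisor meets some chart. The standard coordinates on $\T$ have locally finite Hamiltonian derivations on $\cO(\T)\otimes P_\la$. As $\cO(\T)$ has no proper non-zero Poisson ideal, one of these coordinates, say $w$, has $\{w,e\}$ not divisible by $e$. So $\ad w$ raises the order of every pole by exactly one.

In a finite dimensional $\ad w$-stable space of functions on the chart, pick $g$ such that the order $k$ of the pole of $\xi g$ is maximal. If $k>0$, the identity
\[
\{w,\xi g\}=\xi\{w,g\}-\{\xi w,g\}+d\xi(w,g)
\]
forces $\xi w$ to have a pole of order at least $k$. This bounds $k$.

Now write $\xi=e^{-k}\zeta$, where $\zeta$ is a derivation of $P$ and $k\ge1$. The leading pole of $d\xi$ gives $\zeta\wedge\ad e\equiv0\pmod e$. The values of $\ad e$ include the variables $E_i(t)$ and $E_i(t^2)$, which are coprime in $P/eP$. Hence $\zeta\equiv g\ad e$ for some $g\in P$. If $k\ge2$, adding $\ad(ge^{1-k})/(k-1)$ to $\xi$ lowers $k$. So up to derivations of $P$ we may assume that $\xi=g\sigma$. Then $\ad g\wedge\ad e\equiv0$, and as before $\ad g\equiv g'\ad e$. Replacing $g$ by $g-g'e$, we get $\ad g\equiv0\pmod e$.

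It remains to show that $g$ is constant modulo $e$. Suppose that $\partial g/\partial E_\beta^{(r)}\not\equiv0$ for some $\beta$ and $r$. Take $\beta$ of maximal height, and then $r$ maximal. By Section \ref{se:yangians}, for regular $h\in\fh$ the bracket $\{a(ht^l),E_\beta^{(r)}\}$ is a non-zero multiple of $E_\beta^{(r+l)}$ plus a polynomial in variables of smaller height. So for $l\gg0$, the coefficient of $E_\beta^{(r+l)}$ in $\{a(ht^l),g\}$ is, modulo $e$, a non-zero multiple of $\partial g/\partial E_\beta^{(r)}$. This is a contradiction, and the same argument applies to the $F_\beta^{(r)}$.

Thus $dg\equiv da(p)$ for some $p\in\fh[t]\otimes P/eP$. Bracketing with $E_j(t^l)$ for $l\gg0$ gives $\al_j(p)=0$ for all $j$. So $dg\equiv0$, as required.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:HP}]
We may assume the theorem for $\mu+\al_i^\vee$. The isomorphism \eqref{eq:KPW} commutes with translations of $t$. So the K\"unneth formula gives
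\[
\HP^k(P[e^{-1}])=\La^k(\C\sigma\oplus\fz)\qquad(k\le2).
\]
A Poisson derivation of $P$ therefore has the form $\tau+s\sigma+\ad f$, with $\tau\in\fz$ and $f\in P[e^{-1}]$. If $f$ had a pole, then $\ad f$ would have a pole of order at least two, whereas $\sigma$ has a simple pole. So $f\in P$ and $s=0$.

For $k=2$, take a large $\la$ and a chart whose first step inverts $e$. Restricting to $X$, and then from $\fL$ to $\fh$, we get a map of graded algebras
\[
\HP^*(P[e^{-1}])\to\La^*(\sigma_1,\dots,\sigma_r)\otimes H^*(\fL)\to\La^*(\sigma_1,\dots,\sigma_r)\otimes\La^*\fh^*.
\]
It sends $\sigma$ to $\sigma_1$, and $\tau_K$ to $-\la_K$ plus a combination of the $\sigma_k$. These images are linearly independent, so the map is injective in degree two.

Let $\phi$ be a $2$-cocycle on $P$, and choose $\Theta$ as in Proposition \ref{pr:two}. Then $\phi-\Theta$ lies in the kernel of this map, so $\phi-\Theta=d\xi$ on $P[e^{-1}]$. By Lemma \ref{le:pole}, we can change $\xi$ by a cocycle so that it preserves $P$.
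\end{proof}

\section{Classification of quantizations}

\subsection{From Poisson deformations to quantizations}
It is convenient to treat both kinds of deformation at once, as algebras over the Beilinson-Drinfeld operad; compare \cite[\S7]{BN}. Let $R$ be an Artinian local $\C[[\hbar]]$-algebra, with maximal ideal $\mathfrak m$ and residue field $\C$. A {\bf deformation} of a Poisson algebra $A_0$ over $R$ is a flat associative $R$-algebra $A$ with a Lie bracket, satisfying the Leibniz rule and $fg-gf=\hbar\{f,g\}$, together with a Poisson isomorphism $A/\mathfrak mA\cong A_0$. If $\hbar=0$ in $R$, this is a Poisson deformation. A quantization is the same as a compatible system of deformations over the rings $\C[\hbar]/\hbar^n$.

The following lemma is the standard argument of Schlessinger \cite{Sch}.

\begin{lemma}\label{le:universal}
Let $\mathbb B$ be a finite dimensional vector space, and let $\mathcal A$ be a flat $\cO(\mathbb B)[\hbar]$-algebra, commutative modulo $\hbar$, with fibre $A_0$ at the origin. Assume that the Kodaira-Spencer map $\mathbb B\to\PD(A_0)$ is bijective, and that every Poisson derivation of $A_0$ lifts to an $\cO(\mathbb B)[\hbar]$-linear derivation of $\mathcal A$. Then every deformation of $A_0$ over $R$ is isomorphic to the specialization $\mathcal A(s)$, for a unique $s\in\mathbb B\otimes\mathfrak m$. The isomorphisms can be chosen compatibly along a tower of such rings. If all the data are graded, then $s$ and the isomorphisms can be chosen homogeneous.
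\end{lemma}

\begin{proof}
Let $R'\to R$ be a surjection with kernel $\C\eta$, and let $A_1,A_2$ be two lifts to $R'$ of a deformation $A$ over $R$. Then $A_1\times_AA_2$ is a deformation over $R'\times_RR'\cong R'\times_\C\C[\ep]$. The projection to $\C[\ep]$ kills $\hbar$, so base change gives a class in $\PD(A_0)$. This difference class is additive, and it vanishes if and only if $A_1$ and $A_2$ are isomorphic as lifts of $A$. For $\mathcal A(s)$ and $\mathcal A(s+\eta v)$ it is the Kodaira-Spencer class of $v$. Existence and compatibility follow by induction on the length of $R$.

An automorphism which is the identity modulo $\eta$ has the form $1+\eta\delta$, where $\delta$ is a Poisson derivation of $A_0$. By induction, every automorphism of $\mathcal A(s)$ is a product of elements $\exp(m\tilde\delta)$, with $m\in\mathfrak m$ and $\tilde\delta$ a derivation of $\mathcal A$. So automorphisms lift from $R$ to $R'$. An isomorphism $\mathcal A(s)\cong\mathcal A(s+\eta v)$ can therefore be made the identity over $R$, and then $v=0$. This proves uniqueness.

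In the graded case the difference classes are homogeneous. The equations for trivializing one are affine linear, so a trivialization can be replaced by its part of degree zero.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
The Moyal twist by $\Theta$ changes the bracket modulo $\hbar$ to $\{\,,\}+\Theta$. Treating the coordinates of $\Theta$ as variables of degree one, we obtain graded families $Y_\mu^\Theta$ over $\La^2\fz$ and $Y^\la_\mu(\bc)^\Theta$ over $S_0\oplus\La^2\fz_0$. Their Kodaira-Spencer maps are bijective by Theorems \ref{th:HP} and \ref{th:KS}. By the same theorems, every Poisson derivation of the special fibre is the sum of some $\ad f$ and an element of $\fz$, respectively $\fz_0$. The first lifts to $\hbar^{-1}[\tilde f,-]$, and the second is a derivation of the twisted product.

So Lemma \ref{le:universal} proves (1) and the first assertion of (3). For the second assertion, note that translating and forgetting parameters identifies any $Y^\la_\mu(\bc)$ with a member of the family having $\Theta=0$, and that $\La^2\fz_0=0$ exactly when $\dim\fz_0\le1$.

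For (2), let $\mathcal J$ be such an ideal. Since the quotient is flat, $\mathcal J/\hbar\mathcal J=\cI$, and $\mathcal J$ is stable under $\hbar^{-1}[Y_\mu,-]$. Suppose that $\Psi_\bc(\mathcal J)\subset\hbar^nY^\la_\mu(\bc)$; this holds for $n=1$ and $\bc=0$. Then $\hbar^{-n}\Psi_\bc$ induces an element of $\cN$, which by Lemma \ref{le:normal} equals $\nu_v$ for a unique $v\in S$. By Theorem \ref{th:known}(1), divisibility by powers of $\hbar$ can be tested in $D$. So $-\hbar^nv$ is the unique correction of order $n$ to $\bc$ after which $\Psi_\bc(\mathcal J)$ is divisible by $\hbar^{n+1}$.

In the limit we obtain a unique $\bc$ with $\Psi_\bc(\mathcal J)=0$. The map $Y_\mu/\mathcal J\to Y^\la_\mu(\bc)$ is a map of quantizations, hence an isomorphism. \qed

\begin{example}
Let $G=PGL_4$, $\la=0$ and $\mu=-\al_1^\vee-\al_3^\vee$. Then $X=T^*(\C^\times)^2$, and there are two unframed components. The truncated shifted Yangian is the algebra of $\hbar$-differential operators on $(\C^\times)^2$. In the other quantizations, $[z_{11},z_{31}]$ is a non-zero element of $\hbar^2\C[[\hbar]]$. By Theorem \ref{th:main}, none of these is compatible with a quantization of the ambient space $\W_\mu$.
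\end{example}

\subsection{The universal family}
Now let $\mu$ be dominant. Define $\tilde b\colon S\to S_0$ by forgetting the $C_i$ with $i\notin J$, and translating the roots of the $C_i$ on each component of $J$ so that they sum to zero.

\begin{corollary}\label{co:universal}\mbox{}
\begin{enumerate}
\item If $G$ is simple, then every filtered quantization of $\W_\mu$ is isomorphic to $Y_\mu/(\hbar-1)$.
\item The restriction of $Y^\la_\mu$ to $S_0$ is the universal graded quantization of $\oW^\la_\mu$, and its reduction modulo $\hbar$ is the universal graded Poisson deformation. The whole family $Y^\la_\mu$ is its base change along the surjection $\tilde b$.
\end{enumerate}
In particular, the filtered quantizations of $\oW^\la_\mu$ are parametrized by an affine space of dimension $\sum_{i\in J}\la_i-|\pi_0(J)|$, and all of them are truncated shifted Yangians.
\end{corollary}

\begin{proof}
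All the gradings are positive. So a graded deformation over a connected graded base, such as the Rees algebra of a filtered quantization, is recovered degree by degree from its Artinian quotients. Apply the graded form of Lemma \ref{le:universal} to the two families above, recalling that $\fz_0=0$. The automorphisms $\exp(s\partial_K)$ of $D$ identify $Y^\la_\mu$ with the base change along $\tilde b$.
\end{proof}

\begin{remark}
The family obtained from the Bezrukavnikov-Kaledin quantization of a terminalization has the same universal property \cite[\S3]{Lo}, so it is isomorphic to ours. This proves \cite[Conjecture 4.11]{KWWY}, read in the following way. First, the truncation is the image of the GKLO homomorphism, as in the introduction of that paper. Second, the bases of the two quantum families are identified by the universal property. We do not compute the period coordinates of \cite{BK} as functions of $\bc$ and $\hbar$.
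\end{remark}

\begin{thebibliography}{FKPRW}
\small

\bibitem[ACET]{ACET} F.~Ambrosio, G.~Carnovale, F.~Esposito and L.~Topley, \emph{Universal filtered quantizations of nilpotent Slodowy slices}, arXiv:2005.07599.

\bibitem[BHY]{BHY} M.~Besson, J.~Hong and H.~Yu, \emph{Tangent spaces of spherical Schubert varieties and counterexamples to the reducedness conjecture}, arXiv:2603.17273; \emph{Nonreduced Finkelberg-Mirkovi\'c Schubert schemes}, arXiv:2611.27130.

\bibitem[BK]{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. \textbf{4} (2004).

\bibitem[BDF]{BDF} A.~Braverman, G.~Dobrovolska and M.~Finkelberg, \emph{Gaiotto-Witten superpotential and Whittaker D-modules on monopoles}, Adv. Math. \textbf{300} (2016).

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, with appendices by the authors, J.~Kamnitzer, R.~Kodera, B.~Webster and A.~Weekes, arXiv:1604.03625.

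\bibitem[BN]{BN} D.~Butson and S.~Nair, \emph{On the deformation theory of chiral quantizations}, arXiv:2606.27341.

\bibitem[CCMM]{CCMM} F.~Cohen, R.~Cohen, B.~Mann and R.~J.~Milgram, \emph{The topology of rational functions and divisors of surfaces}, Acta Math. \textbf{166} (1991).

\bibitem[Da]{Da} I.~Danilenko, \emph{Quantum differential equation for slices of the affine Grassmannian}, arXiv:2210.17061.

\bibitem[FKPRW]{FKPRW} M.~Finkelberg, J.~Kamnitzer, K.~Pham, L.~Rybnikov and A.~Weekes, \emph{Comultiplication for shifted Yangians and quantum open Toda lattice}, Adv. Math. \textbf{327} (2018).

\bibitem[GL]{GL} H.~Garland and J.~Lepowsky, \emph{Lie algebra homology and the Macdonald-Kac formulas}, Invent. Math. \textbf{34} (1976).

\bibitem[GWX]{GWX} S.~Gautam, C.~Wendlandt and S.~Xu, \emph{On the uniqueness of Yangians}, arXiv:2506.21904.

\bibitem[GKLO]{GKLO} A.~Gerasimov, S.~Kharchev, D.~Lebedev and S.~Oblezin, \emph{On a class of representations of the Yangian and moduli space of monopoles}, Comm. Math. Phys. \textbf{260} (2005).

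\bibitem[KMWY]{KMWY} J.~Kamnitzer, D.~Muthiah, A.~Weekes and O.~Yacobi, \emph{Reducedness of affine Grassmannian slices in type A}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem[KPW]{KPW} J.~Kamnitzer, K.~Pham and A.~Weekes, \emph{Hamiltonian reduction for affine Grassmannian slices and truncated shifted Yangians}, arXiv:2009.11791.

\bibitem[KWWY]{KWWY} J.~Kamnitzer, B.~Webster, A.~Weekes and O.~Yacobi, \emph{Yangians and quantizations of slices in the affine Grassmannian}, arXiv:1209.0349.

\bibitem[Lo]{Lo} I.~Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, arXiv:1605.00592.

\bibitem[LWW]{LWW} K.~Lu, W.~Wang and A.~Weekes, \emph{Shifted twisted Yangians and affine Grassmannian islices}, arXiv:2510.10652.

\bibitem[MW]{MW} D.~Muthiah and A.~Weekes, \emph{Symplectic leaves for generalized affine Grassmannian slices}, arXiv:1902.09771.

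\bibitem[NW]{NW} H.~Nakajima and A.~Weekes, \emph{Coulomb branches of quiver gauge theories with symmetrizers}, arXiv:1907.06552.

\bibitem[Na]{Na} Y.~Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. \textbf{156} (2011); part II, Kyoto J. Math. \textbf{50} (2010).

\bibitem[Sch]{Sch} M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. \textbf{130} (1968).

\bibitem[Te]{Te} C.~Teleman, \emph{The r\^ole of Coulomb branches in 2D gauge theory}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[WWY]{WWY} B.~Webster, A.~Weekes and O.~Yacobi, \emph{A quantum Mirkovi\'c-Vybornov isomorphism}, Represent. Theory \textbf{24} (2020).

\bibitem[We]{We} A.~Weekes, \emph{Generators for Coulomb branches of quiver gauge theories}, arXiv:1903.07734.

\bibitem[Zh]{Zh} Y.~Zhou, \emph{Note on some properties of generalized affine Grassmannian slices}, arXiv:2011.04109.

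\end{thebibliography}
\end{document}
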